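\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\Crit}{{\mathsf C}}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\allowdisplaybreaks

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}

\title{Monotone finite-range percolation:
a gluing inequality and continuity at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the percolation probability is continuous on the class
of symmetric monotone factors of independent variables with a given
finite range on~$\Z^d$, $d\geq 2$. In particular, these models have no
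infinite cluster at criticality, whether or not they have finite energy.
The main tool is a gluing inequality of Kozma--Nitzan type for
dependent edges.
\end{abstract}

We consider percolation models on~$\Z^d$, $d\geq 2$, that are produced
from independent random variables by a \emph{monotone local rule}.
The formal definition is given below. A typical example is obtained by
running a monotone cellular automaton (majority dynamics or bootstrap
percolation, say) for a fixed number of steps from a Bernoulli
configuration of density~$p$. Other examples are the monotone
enhancements of~\cite{AG91}, the occupied and the vacant set of a
discrete Boolean model with bounded radii, and the excursion sets of a
moving average with a nonnegative, finitely supported kernel and
arbitrary i.i.d.\ noise. In general, such a model has neither a spatial
Markov property nor finite energy. The question we address is whether it
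can have an infinite cluster at its critical point.

For independent edges, the answer is now known to be negative in all
dimensions. Kozma and Nitzan~\cite{KN24} reduced the problem to a
conjectured inequality on finite graphs, one form of which reads
\begin{equation}
\label{KN}
 \IP[o\lr A,\ o\nlr T]\leq \max_{a\in A}\IP[a\nlr T].
\end{equation}
This was proved in 2026 in~\cite{L26} and~\cite{O26}, where independent
hyperedges are also allowed; see~\cite{G26} for an exposition. Another
route to $\theta(p_c)=0$ was found by Wu and Yang~\cite{WY26}, and
Feng~\cite{F26} obtained a version of~\eqref{KN} in which vertices are
replaced by paths. There are extensions to independent long-range
edges~\cite{P26}, and Jiang, Lang and Sun extended the inequality to the
random-cluster model (see the account in~\cite{E26}). Dependent models
in the plane are treated in~\cite{B26}. For monotone local rules,
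however, \eqref{KN} is false (Remark~\ref{r_false}), and we do not know
of a published result that covers this class when $d\geq 3$.

Write~$\M_R$ for the set of laws of bond percolations that are given by
a monotone rule of range~$R$ and have the symmetries of the lattice,
with the topology of weak convergence. Let~$\theta(\mu)$ be the
$\mu$-probability that the cluster of the origin is infinite. Our main
result is the following.

\begin{theo}
\label{t_main}
Let $d\geq 2$ and $R\geq 1$.
\begin{itemize}
\item[(i)] The function~$\theta$ is continuous on~$\M_R$. In
particular, if $p\mapsto\mu_p$ is a continuous map from $[0,1]$
to~$\M_R$ and $p_c=\inf\{p:\theta(\mu_p)>0\}\in(0,1]$, then
$\theta(\mu_{p_c})=0$.
\item[(ii)] If $\mu\in\M_R$ and $\theta(\mu)>0$, then $\mu$ percolates
in $\Z^2\times[-h,h]^{d-2}$ for some finite~$h$.
\end{itemize}
\end{theo}

Thus, in each of the examples above, if the rule is symmetric and the
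law depends continuously on the parameter, then so does the percolation
probability. The new ingredient is a substitute for~\eqref{KN} that holds
for dependent edges. It is stated as Theorem~\ref{t_glue} below and
requires no invariance.

We now fix the notation and define the model. Let $\|\cdot\|$ be the
maximum norm, $\Lambda_r(x)=\{y\in\Z^d:\|y-x\|\leq r\}$,
$\Lambda_r=\Lambda_r(0)$ and $\partial\Lambda_r=\{y:\|y\|=r\}$. The terms
\emph{path} and \emph{connected set} refer to the nearest-neighbour
lattice, whatever the states of the edges. A path may consist of one
vertex, and we identify it with its vertex set. We write ``$U\lr V$
in~$G$'' if some open path contained in~$G$ joins~$U$ to~$V$.

Let $\xi=(\xi_i)$, $i\in\Z^d\times\{1,\ldots,R\}$, be independent and
uniform on~$[0,1]$. For $i=(x,j)$, we say that~$\xi_i$ is \emph{located}
at~$x$, and we put $Q_i=\Lambda_R(x)$. A \emph{monotone factor of
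range~$R$} is a random configuration $\omega=(\omega_e)$ of open
($\omega_e=1$) and closed edges such that each~$\omega_e$ is a measurable
nondecreasing function of those~$\xi_i$ for which~$Q_i$ contains both
endpoints of~$e$. We call these the \emph{variables of~$e$}. The
set~$\M_R$ consists of the laws of such factors that are invariant under
all automorphisms of the lattice. Every real random variable is a
nondecreasing function of a uniform one, so the choice of the uniform law
is no restriction. Site models are included by declaring an edge open
when both its endpoints are.

For $\rho\in(0,1)$, call an edge \emph{$\rho$-forcible} if it is open
whenever all its variables are at least $1-\rho$. Observe that
\begin{equation}
\label{forcible}
 \IP[\omega_e=1]>\rho R|\Lambda_R|
 \quad\Longrightarrow\quad e\text{ is $\rho$-forcible}.
\end{equation}
Indeed, the hypothesis implies that~$e$ is open for some values of its
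variables that are all at most $1-\rho$. Raising the variables of~$e$
may, of course, open other edges too.

\begin{proof}[Proof of Theorem~\ref{t_main}]
The argument rests on the following inequality, which we take for
granted for the moment.

\begin{theo}
\label{t_glue}
There is $c_0=c_0(d,R,\rho)<\infty$ with the following property.
Let~$\omega$ be a monotone factor of range~$R$, let $G\subset\Z^d$ be
finite, and let $O,A\subset G$ and $T\subset D$, where
$D+\Lambda_{2R}\subset G$. Assume that all edges in $D+\Lambda_{2R}$ are
$\rho$-forcible and that, for some $\eta\in(0,1)$,
\begin{equation}
\label{glue_hyp}
 \IP[O\cup\pi\nlr T\text{ in }D]\leq\eta
 \quad\text{for every path $\pi\subset G$ from $O$ to $A$}.
\end{equation}
Then
\[
 \IP[O\lr A\text{ in }G,\ O\nlr T\text{ in }G]
 \leq\frac{c_0}{\ln(1/\eta)}.
\]
\end{theo}

We use it to show that percolation is equivalent to a condition in a
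finite box. Say that \emph{$\Crit(n,\eta)$ holds} if
\[
 \IP[U\nlr\Lambda_n\text{ in }\Lambda_{5n}]<\eta
 \quad\text{for every connected $U\subset\Lambda_{3n}$ with $|U|\geq n$}.
\]
First we check that this condition is necessary. The seeds and the
steering used here go back to~\cite{BGN91,GM90}.

\begin{lem}
\label{l_necessary}
If $\mu\in\M_R$ and $\theta(\mu)>0$, then for every $\eta\in(0,1)$ there
is $n\geq 2R$ such that $\Crit(n,\eta)$ holds.
\end{lem}

\begin{proof}
By symmetry, all edges have the same positive probability of being open.
By~\eqref{forcible}, they are $\rho$-forcible for some~$\rho$. Choose
$\eta_1\in(0,1)$ with $5dc_0/\ln(1/\eta_1)<\eta$.

A \emph{facet} of~$\Lambda_s$ is one of the $d2^d$ sets
\[
 F(j,\sigma)=\{y\in\Lambda_s:\sigma_jy_j=s,\ \sigma_ky_k\geq0
 \text{ for all }k\},\qquad 1\leq j\leq d,\quad\sigma\in\{-1,1\}^d.
\]
The law~$\mu$ is finitely dependent, hence ergodic, so
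$\IP[\Lambda_\ell\nlr\infty]\to0$ as $\ell\to\infty$. By symmetry and the
Harris inequality, we can fix~$\ell$ such that, for all $s\geq\ell$ and
all facets~$F$ of~$\Lambda_s$,
\[
 \IP[\Lambda_\ell\nlr F\text{ in }\Lambda_s]
 \leq\IP[\Lambda_\ell\nlr\infty]^{1/(d2^d)}\leq\eta_1/4.
\]
We claim that there is~$m$ such that, for all $s\geq \ell$, every set~$V$
of~$m$ vertices and any facets $(F_x)_{x\in V}$ of~$\Lambda_s$,
\begin{equation}
\label{seeds}
 \IP[x\nlr x+F_x\text{ in }\Lambda_s(x)\text{ for all }x\in V]\leq\eta_1.
\end{equation}
Pick $m'$ vertices of~$V$ at mutual distances greater than $2\ell+2R$;
we can make~$m'$ as large as we like by increasing~$m$. Let~$Z$ count
those picked~$x$ for which all edges of~$\Lambda_\ell(x)$ are open.
Let~$Z'$ count those for which, in addition,
$\Lambda_\ell(x)\nlr x+F_x$ in~$\Lambda_s(x)$. Then~$Z$ is binomial with
parameters~$m'$ and some $q>0$, and $\IE Z'\leq m'q\eta_1/4$ by the Harris
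inequality. On the event in~\eqref{seeds} we have $Z'=Z$, so its
probability is at most $\IP[Z\leq m'q/2]+\eta_1/2$. This
gives~\eqref{seeds} for large~$m'$.

Take $s\geq\max(\ell,R,5dm)$ and $n=2s$. Let $u^0,\ldots,u^{5d}$ be
vectors leading from $(6,\ldots,6)$ to $(1,\ldots,1)$, one coordinate
being lowered by~$1$ at each step. Put
\[
 A_t=\{x:|x_k|\leq su^t_k+tm\text{ for all }k\}.
\]
Then $A_0=\Lambda_{3n}$ and $A_{5d}\subset\Lambda_n$. Let $t<5d$ and
$x\in A_t+\Lambda_m$. If~$j$ is the coordinate lowered next and
$\sigma_kx_k\leq0$ for all~$k$, then $x+F(j,\sigma)\subset A_{t+1}$.
Also, $\Lambda_s(x)\subset\Lambda_{4n}$.

Now let~$U$ be as in $\Crit(n,\eta)$, and let~$\pi$ be a path from~$U$
to~$A_t$. The set $U\cup\pi$ is connected and has at least~$m$ vertices,
so it has~$m$ vertices in $A_t+\Lambda_m$. By~\eqref{seeds},
Theorem~\ref{t_glue} applies with~$\eta_1$ and with $O=U$, $A=A_t$,
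$T=A_{t+1}$, $D=\Lambda_{4n}$, $G=\Lambda_{5n}$. Since $U\subset A_0$,
summing over~$t$ gives
$\IP[U\nlr\Lambda_n\text{ in }\Lambda_{5n}]\leq5dc_0/\ln(1/\eta_1)<\eta$.
\end{proof}

The condition is also sufficient, with a threshold that does not depend
on~$n$.

\begin{prop}
\label{p_sufficient}
For every $\eps>0$ there is $\eta=\eta(\eps,d,R,\rho)>0$ such that the
following holds. Let $\mu\in\M_R$ be the law of a monotone factor of
range~$R$ whose edges are all $\rho$-forcible, and assume $\Crit(n,\eta)$
for some $n\geq2R$. Then every connected $U\subset\Lambda_{3n}$ with
$|U|\geq n$ satisfies
\[
 \IP\big[U\lr\infty\text{ in }\Z^2\times[-6n,6n]^{d-2}\big]\geq1-\eps.
\]
\end{prop}

\begin{proof}
We adapt the dynamic renormalization of~\cite[Section~4]{KN24}.
Theorem~\ref{t_glue} carries a connection from one box to the next at the
price of a small error. To keep these errors from accumulating, we stop
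revealing variables at a moment when the conditional probability of
reaching the next target is close to~$1$. There are three steps: one
move, one corridor, and a comparison with site percolation on~$\Z^2$.

Choose $\delta>0$ such that, for Bernoulli site percolation on~$\Z^2$
with parameter $1-12\delta$, the origin is in an infinite cluster with
probability at least $1-\eps$. Choose~$k$ with
$(1-\delta/2)^k\leq\delta$, put $L=14k+1$, and take $\eta\leq\delta$ with
$c_0/\ln(1/\eta)\leq\delta/(2L)$. Fix~$U$.

\smallskip
\noindent
\textit{Step 1.}
Let $\|z-z'\|\leq n$, and let~$G$ be a finite set containing
$U\cup\Lambda_{6n}(z')$. If~$\F$ is generated by variables located
outside $\Lambda_{7n}(z')$, then
\begin{equation}
\label{one_move}
 \IP[U\lr\Lambda_n(z)\text{ in }G,\
     U\nlr\Lambda_n(z')\text{ in }G\mid\F]\leq\frac{\delta}{2L}.
\end{equation}
Indeed, once those variables are frozen, $\omega$ is still a monotone
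factor of range~$R$, and the edges in $\Lambda_{6n}(z')$ are unaffected.
If~$\pi$ is a path from~$U$ to~$\Lambda_n(z)$, then $U\cup\pi$ has a
connected subset of~$n$ vertices inside
$\Lambda_{2n}(z)\subset\Lambda_{3n}(z')$. Hence $\Crit(n,\eta)$
gives~\eqref{glue_hyp} with $O=U$, $A=\Lambda_n(z)$, $T=\Lambda_n(z')$
and $D=\Lambda_{5n}(z')$, and~\eqref{one_move} follows from
Theorem~\ref{t_glue}.

\smallskip
\noindent
\textit{Step 2.}
Identify~$\Z^2$ with $\Z^2\times\{0\}^{d-2}$. The \emph{room} of
$v\in\Z^2$ is $\Lambda_{7n}(Lnv)$. For neighbours $v,w\in\Z^2$, put
$z_t=Lnv+tn(w-v)$, and call
$[v,w]=\bigcup_{t=0}^L\Lambda_{7n}(z_t)$ a \emph{corridor}. As
$L\geq15$, two distinct corridors are disjoint unless they have a common
endpoint, in which case their intersection is the room of that endpoint.

Suppose that some variables have been revealed, none of them located
in~$[v,w]$, and let~$\IP'$ be the conditional law. Let
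$G\supset U\cup\Lambda_{6n}(z_0)$ be a finite set such that
$G+\Lambda_n$ meets $[v,w]$ only in the room of~$v$. Define
\[
 G_t=G\cup\bigcup_{u=0}^t\Lambda_{6n}(z_u),\qquad
 B_t=\{U\lr\Lambda_n(z_t)\text{ in }G_t\}.
\]
Let~$\F_t$ be generated by the variables located in $G_t+\Lambda_n$, so
that $B_t\in\F_t$. Let~$\tau$ be the first
$t\in\{0,14,\ldots,14(k-1)\}$ for which
$\IP'[B_L\mid\F_t]\geq1-\delta$, with $\tau=\infty$ if there is none. We
claim that
\begin{equation}
\label{corridor}
 \IP'[B_0]\geq1-\delta\quad\Longrightarrow\quad
 \IP'[B_0,\ \tau<\infty]\geq1-3\delta.
\end{equation}

By~\eqref{one_move}, the events $B_0,\ldots,B_L$ all occur with
probability at least $1-3\delta/2$. For $u\geq t+15$, the box
$\Lambda_{7n}(z_u)$ is disjoint from $G_t+\Lambda_n$, so~\eqref{one_move}
also gives $\IP'[B_{t+14}\setminus B_L\mid\F_t]\leq\delta/2$. Therefore,
for $t\in\{0,14,\ldots,14(k-1)\}$,
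\[
 \IP'[B_{t+14}\mid\F_t]\leq1-\delta/2\quad\text{on }\{\tau>t\}.
\]
By successive conditioning, the probability that $\tau=\infty$ and all
the~$B_t$ occur is at most $(1-\delta/2)^k\leq\delta$. This
proves~\eqref{corridor}. Note that~$\tau$ is found without revealing any
variable in the room of~$w$.

\smallskip
\noindent
\textit{Step 3.}
We examine sites of~$\Z^2$ one at a time. Each site is \emph{new},
\emph{waiting} or \emph{examined}. A waiting site~$v$ carries a
set~$G(v)$ and the event
$B(v)=\{U\lr\Lambda_n(Lnv)\text{ in }G(v)\}$. At the start only the origin
is waiting, with $G(0)=\Lambda_{6n}$, and all other sites are new.

To examine a waiting site~$v$, reveal the variables located in
$G(v)+\Lambda_n$. Then, for each new neighbour~$w$, take $G=G(v)$ in
Step~2 and reveal variables along $[v,w]$ up to the index
$\min(\tau,14(k-1))$. Declare~$v$ \emph{good} if~$B(v)$ occurs and
$\tau<\infty$ for all these~$w$. In that case each such~$w$ becomes a
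waiting child of~$v$, with $G(w)=G_L$. Thus $G(w)+\Lambda_n$ is the union
of the corridors along the line of ancestors of~$w$.

Two properties are preserved by this procedure:
\begin{itemize}
\item[(a)] no variable has been revealed in a corridor whose two
endpoints are unexamined;
\item[(b)] if~$w$ is waiting, then~$B(w)$ has conditional probability at
least $1-\delta$.
\end{itemize}
Property~(a) holds because we only work in corridors with an examined
endpoint and never enter the room of an unexamined site. Property~(b)
holds for the origin by $\Crit(n,\eta)$. For a child~$w$ of~$v$, it holds
when~$w$ starts waiting, by the definition of~$\tau$. The unrevealed
variables on which~$B(w)$ depends are then located in $[v,w]$, outside the
room of~$v$. None of them is touched until~$w$ is examined, so the
conditional probability of~$B(w)$ does not change in the meantime.

By (a), (b) and~\eqref{corridor}, each examined site is good with
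conditional probability at least $1-12\delta$ given the past. By the
usual sequential coupling (as in~\cite{GM90}), the set of good sites
contains the cluster of the origin in a Bernoulli site percolation with
that parameter. So it is infinite with probability at least $1-\eps$.
Since~$B(v)$ occurs for every good~$v$, and
$G(v)\subset\Z^2\times[-6n,6n]^{d-2}$, the proposition follows.
\end{proof}

We return to Theorem~\ref{t_main}. Part~(ii) follows from
Lemma~\ref{l_necessary} and Proposition~\ref{p_sufficient}. For
part~(i), let $\mu_j\to\mu$ in~$\M_R$. Since
$\theta(\mu)=\inf_n\mu[0\lr\partial\Lambda_n]$, the function~$\theta$ is
upper semicontinuous. It remains to show that
$\liminf_j\theta(\mu_j)\geq\theta(\mu)$ when $\theta(\mu)>0$.

By~\eqref{forcible}, there is~$\rho$ such that all edges are
$\rho$-forcible under~$\mu_j$ for large~$j$. Fix $\eps\in(0,1)$,
take~$\eta$ from Proposition~\ref{p_sufficient}, and use
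Lemma~\ref{l_necessary} to find $n\geq 2R$ such that~$\mu$ satisfies
$\Crit(n,\eta)$. This condition consists of finitely many strict
inequalities for local events, so~$\mu_j$ satisfies it for large~$j$.

Every path from~$0$ to~$\partial\Lambda_n$ contains a connected subset
of~$\Lambda_n$ with~$n$ vertices. By Proposition~\ref{p_sufficient}, it
is connected to infinity with $\mu_j$-probability at least $1-\eps$.
Apply Theorem~\ref{t_glue} with $O=\{0\}$, $A=\partial\Lambda_n$,
$T=\partial\Lambda_M$, $D=\Lambda_M$ and $G=\Lambda_{M+2R}$, and let
$M\to\infty$. We obtain
\[
 \theta(\mu_j)\geq\mu_j[0\lr\partial\Lambda_n]-\frac{c_0}{\ln(1/\eps)}.
\]
The first term on the right tends to
$\mu[0\lr\partial\Lambda_n]\geq\theta(\mu)$, and~$\eps$ is arbitrary.
Theorem~\ref{t_main} is thus reduced to Theorem~\ref{t_glue}.
\end{proof}

\begin{rem}
\label{r_false}
Inequality~\eqref{KN} fails when edges share variables. Let $M\geq3$, and
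let $\zeta_1,\ldots,\zeta_M$ be independent bits, each equal to~$0$ with
probability~$1/M$. Join a vertex~$o$ to each of $a_1,\ldots,a_M$ by its
own path of $M-1$ edges, the states along the $j$th path being~$\zeta_k$,
$k\neq j$. Join~$a_j$ to a vertex~$t$ by an edge with state~$\zeta_j$.
Then $\IP[a_j\nlr t]\leq1/M$. But with probability at least~$1/e$ exactly
one bit vanishes, and then~$o$ is connected to some~$a_j$ and not to~$t$.
\end{rem}

We now turn to Theorem~\ref{t_glue}. For independent edges, the
comparison with fixed paths is due to Feng~\cite[Theorem~2]{F26}, with the
bound~$\eta^{1/3}$. According to~\cite{F26}, a logarithmic bound was also
claimed for that case by Demin. We use the random path
of~\cite[Lemmas~1 and~2]{F26}, whose construction we recall. The rest of
the proof in~\cite{F26} proceeds by deletion and contraction and uses the
conditional correlation inequality of~\cite{BHK06}. These tools are not
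available here, and we replace them by an estimate on the drift of an
exploration martingale.

Let~$H$ be a finite graph, and let $O,A$ be nonempty sets of its vertices.
Add a vertex~$o'$ adjacent to all of~$O$, a vertex~$o$ adjacent only
to~$o'$, and, for each $a\in A$, a vertex~$\hat a$ adjacent only to~$a$.
Put $\widehat A=\{\hat a:a\in A\}$. Then replace every vertex~$v$ of degree
$g>3$ by a chain of~$g$ vertices, each of which receives one of the edges
at~$v$. These vertices (or~$v$ itself, if it is not replaced) are said to
\emph{lie over}~$v$. All the added edges are permanently open. In the
resulting graph all degrees are at most~$3$, and~$o$ and the vertices
of~$\widehat A$ have degree~$1$. A vertex lying over $v\in H$ is connected
to~$o$ if and only if $O\lr v$ in~$H$.

Given a configuration~$\omega$ with $O\lr A$, start a walk at~$o$ and stop
it on~$\widehat A$. At each step, it chooses uniformly among the open edges
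leading to an unvisited vertex from which~$\widehat A$ can be reached by an
open path through unvisited vertices. For a self-avoiding path~$\gamma$
from~$o$ to~$\widehat A$, let $W_\gamma(\omega)$ be the probability that the
walk follows~$\gamma$, and put $W_\gamma(\omega)=0$ if $O\nlr A$. Thus
\begin{equation}
\label{sum_one}
 \sum_\gamma W_\gamma(\omega)=\1\{O\lr A\}.
\end{equation}
Let~$S$ be the set of interior vertices of~$\gamma$. Remove the edges
of~$\gamma$, and call the open clusters that then meet~$S$ the \emph{side
clusters}. Let $b=b(\gamma,\omega)$ be the number of side clusters that do
not meet~$\widehat A$.

\begin{lem}
\label{l_path}
We have $W_\gamma(\omega)=2^{b-|S|}\,\1\{\gamma\text{ is open}\}$.
Consequently, if~$\gamma$ is open in~$\omega$ and~$\omega'$ is obtained
from~$\omega$ by opening at most~$K$ edges, then
\begin{equation}
\label{stable}
 2^{-K}W_\gamma(\omega)\leq W_\gamma(\omega')\leq W_\gamma(\omega).
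\end{equation}
\end{lem}

\begin{proof}
Let~$\gamma$ be open. Each vertex of~$S$ has at most one edge
off~$\gamma$, so it cannot be an interior vertex of a self-avoiding path in
a side cluster. It follows that a walk that has followed~$\gamma$ up to
$v\in S$ has two choices if the side cluster of~$v$ contains a later vertex
of~$S$ or a vertex of~$\widehat A$, and one choice otherwise. The second
case occurs exactly~$b$ times, which gives the formula. Opening an edge
off~$\gamma$ either leaves~$b$ unchanged or decreases it by~$1$,
whence~\eqref{stable}.
\end{proof}

We will need one deterministic consequence. It is an undirected version
of the anti-isolation lemma from parameterized complexity;
see~\cite{PW18}.

\begin{lem}
\label{l_isolation}
Let~$\omega$ be a configuration on a finite graph, $T$ a set of vertices,
and $y_1,\ldots,y_m$ vertices. Suppose that for each~$j$ one can close at
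most~$K$ edges of~$\omega$ so that $T\lr y_j$ and $T\nlr y_k$ for all
$k\neq j$. Then $m\leq2^K$.
\end{lem}

\begin{proof}
Use the random path with $O=T$ and $A=\{y_1,\ldots,y_m\}$. In the $j$th
reduced configuration it surely ends at~$\hat y_j$. By~\eqref{stable}, in
the configuration~$\omega$ it ends at~$\hat y_j$ with probability at
least~$2^{-K}$. Now sum over~$j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_glue}]
Here is the idea. Select the random path from~$O$ to~$A$, and then explore
the cluster of~$T$. If the variables met by this exploration were unbiased,
the cluster would hit the path or~$O$ with probability at least $1-\eta$.
We split the bias into two parts. One part is controlled by a martingale,
in the spirit of~\cite{AKN87}. The other is bounded by the expected number
of places where the cluster of~$T$ comes close to the selected path
although $O\nlr T$, and this number turns out to be bounded.

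We may assume that $O,A,T$ are nonempty. Apply the construction above to
the graph induced on~$G$; all configurations below are restricted to~$G$.
Write $\pi(\gamma)\subset G$ for the set of vertices over which~$\gamma$
passes. It contains a path from~$O$ to~$A$, and if~$\gamma$ is open then
each of its vertices is connected to~$O$ in~$G$. Put
\[
 N=\{O\nlr T\text{ in }G\},\qquad K=(2d+2)|\Lambda_{3R}|.
\]
The number~$K$ bounds both the number of edges in a box of radius~$3R$ and
the number of vertices lying over any~$Q_i$. By~\eqref{sum_one}, the
probability to be estimated is $\sum_\gamma\IE[W_\gamma\1_N]$. All sums
over~$i$ below run over the finitely many indices with
$Q_i\cap D\neq\emptyset$. For these, $Q_i\subset D+\Lambda_{2R}$.

\smallskip
\noindent
\textit{Step 1.}
Let $Y=\{y:T\lr y\text{ in }D\}$. We explore~$Y$ as follows. Call a vertex
\emph{known} if it is joined to~$T$ in~$D$ by an open path all of whose
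edges have had all their variables revealed. As long as possible, reveal
the first unrevealed~$\xi_i$, in some fixed order, such that~$Q_i$ contains
a known vertex. At the end the set of known vertices is~$Y$, and~$\xi_i$
has been revealed if and only if $Q_i\cap Y\neq\emptyset$. Neither this
event nor the history preceding the step at which~$\xi_i$ is revealed
depends on the value of~$\xi_i$.

Fix~$\gamma$, and let $V_\gamma=\{Y\cap(O\cup\pi(\gamma))=\emptyset\}$.
This event is decreasing, and $\IP[V_\gamma]\leq\eta$ by~\eqref{glue_hyp}.
If~$\xi_i$ is revealed, let~$r_i$ be the ratio of the conditional
probabilities of~$V_\gamma$ just after and just before it is revealed. Put
$r_i=1$ if~$\xi_i$ is not revealed or if the denominator vanishes. With the
other variables fixed, $r_i$ is a nonnegative nonincreasing function
of~$\xi_i$ with integral~$1$. Almost surely on~$V_\gamma$, we have
$\prod_ir_i=1/\IP[V_\gamma]\geq1/\eta$. Define
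\[
 X_i=\ln\frac{1+r_i}{2},\qquad a_i=-\int_0^1X_i\,d\xi_i,\qquad
 \Delta_i=X_i+a_i.
\]
These quantities depend on~$\gamma$, which we omit from the notation. By
Jensen's inequality, $a_i\geq0$. As a function of~$\xi_i$, the
increment~$\Delta_i$ is nonincreasing, has integral~$0$, and is at least
$-\ln2$. In particular,
\begin{equation}
\label{Delta_plus}
 \int_0^1\Delta_i^+\,d\xi_i\leq1.
\end{equation}
For $\lambda\in[0,1]$ and $x\geq-\ln2$ we have
$e^{\lambda x}-1-\lambda x\leq2\lambda^2(e^x-1-x)$. (For $x\geq0$ compare
the power series; for $x<0$ the left side is at most $\lambda^2x^2/2$,
while $e^x-1-x\geq x^2/4$.) Since $\int e^{X_i}d\xi_i=1$, this gives
$\int e^{\lambda X_i}d\xi_i\leq1-\lambda a_i+2\lambda^2a_i$, and so
\begin{equation}
\label{mgf}
 \int_0^1e^{\lambda\Delta_i}\,d\xi_i\leq e^{2\lambda^2a_i}.
\end{equation}
If~$\gamma$ is open and~$N$ occurs, then~$V_\gamma$ occurs. As
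$X_i\geq\frac12\ln r_i$, we conclude that
\begin{equation}
\label{start}
 \tfrac12\ln(1/\eta)\,\IE[W_\gamma\1_N]
 \leq\sum_i\IE[W_\gamma\1_N\Delta_i]-\IE\Big[W_\gamma\1_N\sum_ia_i\Big].
\end{equation}

\smallskip
\noindent
\textit{Step 2.}
Colour each vertex of~$S$ red or blue by a fair coin, independently of
everything else. The \emph{red set} is the union of the side clusters of
the red vertices. Let~$\W_\gamma$ be the event that~$\gamma$ is open and
the red set contains no blue vertex and no vertex of~$\widehat A$. By
Lemma~\ref{l_path}, $\IP[\W_\gamma\mid\xi]=W_\gamma(\omega)$. Moreover,
given~$\xi$ and~$\W_\gamma$, the side clusters that meet~$\widehat A$ are
blue, and the others have independent fair colours.

Let~$J$ be the set of indices~$i$ such that some vertex of~$\gamma$ or of
the red set lies over~$Q_i$. Given the colours, we can find~$J$ by
revealing first the variables with $Q_i\cap\pi(\gamma)\neq\emptyset$ and
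then exploring the red set. This reveals exactly the variables
$(\xi_i)_{i\in J}$, and it decides whether~$\W_\gamma$ occurs.
Let~$\mathcal G$ be the resulting $\sigma$-algebra, colours included.
Given~$\mathcal G$, the other variables are independent and uniform.

Run the exploration of~$Y$ under this conditional law. At each step with
$i\notin J$ we can use~\eqref{mgf}, and therefore
\[
 \IE\Big[\exp\Big(\lambda\sum_{i\notin J}\Delta_i-2\lambda^2\sum_ia_i\Big)
 \Bigm|\mathcal G\Big]\leq1.
\]
For $\lambda=2^{-K-1}$, the exponent equals $2^{-2K-1}\Psi_\gamma$, where
$\Psi_\gamma=2^K\sum_{i\notin J}\Delta_i-\sum_ia_i$. Using $x^+\leq e^x$,
we get $\IE[\Psi_\gamma^+\mid\mathcal G]\leq2^{2K+1}$. Since
$\W_\gamma\in\mathcal G$, it follows from~\eqref{sum_one} that
\begin{equation}
\label{martingale}
 \sum_\gamma\IE[\1_{\W_\gamma}\1_N\Psi_\gamma]
 \leq2^{2K+1}\sum_\gamma\IP[\W_\gamma]\leq2^{2K+1}.
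\end{equation}

\smallskip
\noindent
\textit{Step 3.}
Next we compare the right-hand side of~\eqref{start}
with~\eqref{martingale}, one variable at a time. Put
$W_\gamma^i=\IP[\W_\gamma,\ i\notin J\mid\xi]$. Say that~$\gamma$
\emph{visits}~$Q_i$ if $\pi(\gamma)\cap Q_i\neq\emptyset$; in that case
$W_\gamma^i=0$. If~$\gamma$ does not visit~$Q_i$, then
\begin{equation}
\label{Wi}
 W_\gamma^i\text{ does not depend on }\xi_i,\qquad\text{and}\qquad
 W_\gamma\leq2^KW_\gamma^i.
\end{equation}
Indeed, when $i\notin J$, changing~$\xi_i$ affects neither~$\gamma$ nor any
edge incident to the red set. This proves the first claim. For the second,
at most~$K$ side clusters have a vertex over~$Q_i$. Given~$\xi$
and~$\W_\gamma$, they are all blue with probability at least~$2^{-K}$.

Fix~$i$ and all the variables except~$\xi_i$, and let~$\omega^s$ be the
configuration for $\xi_i=s$. The set $\Sigma=\{s:\omega^s\in N\}$ is an
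initial interval of~$[0,1]$. Suppose that~$\xi_i$ is revealed and
that~$\Sigma$ has positive length. As~$s$ runs through~$\Sigma$, the
configuration~$\omega^s$ runs through a finite increasing sequence. Among
the values taken on intervals of positive length, let~$\omega_-$ be the
first and~$\omega_*$ the last. Define
\[
 \nu_i=\sum_{\gamma\text{ visits }Q_i}W_\gamma(\omega_*).
\]
If~$\xi_i$ is not revealed or~$\Sigma$ has length zero, put $\nu_i=0$; all
the integrals below then vanish.

If~$\gamma$ visits~$Q_i$, then~\eqref{stable} and~\eqref{Delta_plus} give
\begin{equation}
\label{visits}
 \int_\Sigma W_\gamma(\omega^s)\Delta_i\,ds\leq2^KW_\gamma(\omega_*).
\end{equation}
If~$\gamma$ does not visit~$Q_i$, then whether it is open does not depend
on~$s$. By~\eqref{stable}, we then have
$W_\gamma(\omega_*)\leq W_\gamma(\omega^s)\leq W_\gamma(\omega_-)$ for
almost every $s\in\Sigma$. Also $\int_\Sigma\Delta_i\,ds\geq0$,
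because~$\Delta_i$ is nonincreasing with integral~$0$.
Using~\eqref{Delta_plus} and then~\eqref{Wi}, we obtain
\begin{align}
 \int_\Sigma W_\gamma(\omega^s)\Delta_i\,ds
 &\leq W_\gamma(\omega_*)\int_\Sigma\Delta_i\,ds
   +W_\gamma(\omega_-)-W_\gamma(\omega_*)\nonumber\\
 &\leq2^K\int_\Sigma W_\gamma^i\Delta_i\,ds
   +W_\gamma(\omega_-)-W_\gamma(\omega_*).
\label{avoids}
\end{align}
The weight lost by the paths that avoid~$Q_i$ can only go to paths that
visit it. More precisely, by~\eqref{sum_one} and $\omega_-\leq\omega_*$,
\[
 \sum_{\gamma\text{ does not visit }Q_i}W_\gamma(\omega_-)
 \leq\sum_\gamma W_\gamma(\omega_*)
 =\nu_i+\sum_{\gamma\text{ does not visit }Q_i}W_\gamma(\omega_*).
\]
Now sum~\eqref{visits} and~\eqref{avoids} over~$\gamma$, and integrate over
the remaining variables:
\[
 \sum_\gamma\IE[W_\gamma\1_N\Delta_i]
 \leq2^K\sum_\gamma\IE\big[\1_{\W_\gamma}\1_N\1\{i\notin J\}\Delta_i\big]
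 +(2^K+1)\,\IE\nu_i.
\]
Together with~\eqref{start} and~\eqref{martingale}, this yields
\begin{equation}
\label{almost}
 \tfrac12\ln(1/\eta)\sum_\gamma\IE[W_\gamma\1_N]
 \leq2^{2K+1}+(2^K+1)\sum_i\IE\nu_i.
\end{equation}

\smallskip
\noindent
\textit{Step 4.}
It remains to bound $\sum_i\IE\nu_i$. We open the box~$Q_i$ and show that
its position can be recovered up to a bounded number of choices. This is
similar to the surgery along a distinguished path in~\cite{DST16}. Here we
have no control over the edges that open around~$Q_i$, and
Lemma~\ref{l_isolation} is used to deal with them.

Let~$\xi_i$ be located at~$x$. Call~$i$ a \emph{gate} for $(\omega,\gamma)$
if
\begin{itemize}
\item all edges of~$Q_i$ are open in~$\omega$, and~$\gamma$ visits~$Q_i$;
\item by closing some edges of $\Lambda_{3R}(x)$, one can obtain a
configuration in which~$\gamma$ is open, $N$ occurs, and $T\lr Q_i$ in~$G$.
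\end{itemize}
We claim that any pair $(\omega,\gamma)$ has at most $2^KR|\Lambda_{4R}|$
gates. It is enough to show that a family of gates whose locations are more
than~$4R$ apart has at most~$2^K$ members. For each~$i$ in such a family,
fix a configuration~$\omega_{(i)}$ as in the definition and a vertex
$y_i\in Q_i$ connected to~$T$ in it. If~$i'$ is another member, then all
edges of~$Q_{i'}$ are still open in~$\omega_{(i)}$, and~$Q_{i'}$ is visited
by the open path~$\gamma$. So, in~$\omega_{(i)}$, the vertex~$y_{i'}$ is
connected to~$O$, and hence not to~$T$. Lemma~\ref{l_isolation} now proves
the claim.

Fix~$i$, located at~$x$. Define~$\xi'$ by $\xi'_j=1-\rho(1-\xi_j)\geq\xi_j$
for the variables located in $\Lambda_{2R}(x)$, and $\xi'_j=\xi_j$ for the
others. The law of~$\xi'$ has density at most $\rho^{-R|\Lambda_{2R}|}$
with respect to that of~$\xi$. Let~$\omega'$ be the configuration defined
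by~$\xi'$. All edges of~$Q_i$ are open in~$\omega'$, because they are
$\rho$-forcible.

Suppose that $\nu_i>0$. The edges not contained in~$Q_i$ do not depend
on~$\xi_i$, so $\omega'\geq\omega_*$, and these two configurations differ
only inside $\Lambda_{3R}(x)$. In~$\omega_*$ the event~$N$ occurs, and
$T\lr Q_i$ because~$\xi_i$ is revealed. Hence~$i$ is a gate for
$(\omega',\gamma)$ whenever~$\gamma$ contributes to~$\nu_i$.
By~\eqref{stable},
\[
 \nu_i\leq2^K\sum_\gamma W_\gamma(\omega')
 \1\{i\text{ is a gate for }(\omega',\gamma)\}.
\]
Take expectations, use the bound on the density, and sum over~$i$:
\begin{align*}
 \sum_i\IE\nu_i
 &\leq2^K\rho^{-R|\Lambda_{2R}|}\,
 \IE\sum_\gamma W_\gamma(\omega)\,
 \big|\{\text{gates for }(\omega,\gamma)\}\big|\\
 &\leq4^K\rho^{-R|\Lambda_{2R}|}R|\Lambda_{4R}|.
\end{align*}
So the right-hand side of~\eqref{almost} is bounded in terms of $d$, $R$
and~$\rho$ only. This proves Theorem~\ref{t_glue}, and with it
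Theorem~\ref{t_main}.
\end{proof}

\begin{rem}
The constant~$c_0$ obtained above is exponential in a power of~$R$, and the
proof uses the finiteness of the range in an essential way. It says nothing
about strongly correlated models, such as the level sets of the massless
Gaussian free field or the vacant set of random interlacements.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AG91}
M.~Aizenman, G.~Grimmett (1991)
Strict monotonicity for critical points in percolation and ferromagnetic
models.
\textit{J. Statist. Phys.} \textbf{63}, 817--835.

\bibitem{AKN87}
M.~Aizenman, H.~Kesten, C.M.~Newman (1987)
Uniqueness of the infinite cluster and continuity of connectivity functions
for short and long range percolation.
\textit{Comm. Math. Phys.} \textbf{111}, 505--531.

\bibitem{B26}
R.~Baldasso (2026)
No infinite clusters at criticality for two-dimensional dependent
percolation under abstract hypotheses. arXiv:2607.13308.

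\bibitem{BGN91}
D.J.~Barsky, G.R.~Grimmett, C.M.~Newman (1991)
Percolation in half-spaces: equality of critical densities and continuity
of the percolation probability.
\textit{Probab. Theory Related Fields} \textbf{90}, 111--148.

\bibitem{BHK06}
J.~van den Berg, O.~H\"aggstr\"om, J.~Kahn (2006)
Some conditional correlation inequalities for percolation and related
processes.
\textit{Random Structures Algorithms} \textbf{29}, 417--435.

\bibitem{DST16}
H.~Duminil-Copin, V.~Sidoravicius, V.~Tassion (2016)
Absence of infinite cluster for critical Bernoulli percolation on slabs.
\textit{Comm. Pure Appl. Math.} \textbf{69}, 1397--1411.

\bibitem{E26}
Exploration-based proof of the Kozma--Nitzan inequality (2026).
arXiv:2612.12949.

\bibitem{F26}
Y.~Feng (2026)
Polynomial decay of the one-arm probability for critical percolation in
dimensions three and higher. arXiv:2612.24674.

\bibitem{G26}
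J.-B.~Gou\'er\'e (2026)
On the proof of the Kozma--Nitzan conjecture. arXiv:2610.30063.

\bibitem{GM90}
G.R.~Grimmett, J.M.~Marstrand (1990)
The supercritical phase of percolation is well behaved.
\textit{Proc. Roy. Soc. London Ser. A} \textbf{430}, 439--457.

\bibitem{KN24}
G.~Kozma, S.~Nitzan (2024)
A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality.
arXiv:2401.12397.

\bibitem{L26}
J.~Leder (2026)
$\theta(p_c)=0$ for Bernoulli bond percolation on~$\Z^d$ in all dimensions
$d\geq2$. Lean~4 formalization, produced by Anthropic's Claude under the
direction of J.~Leder.

\bibitem{O26}
OpenAI (2026)
Critical bond and site percolation on the cubic lattice.
Preprint, \texttt{github.com/openai/math}.

\bibitem{P26}
Y.R.~Pei (2026)
No infinite cluster at criticality for long-range percolation with
fast-decaying interactions. arXiv:2611.01490.

\bibitem{PW18}
M.~Pilipczuk, M.~Wahlstr\"om (2018)
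Directed multicut is W[1]-hard, even for four terminal pairs.
\textit{ACM Trans. Comput. Theory} \textbf{10} (3).

\bibitem{WY26}
W.~Wu, S.~Yang (2026)
A new proof for $\theta(p_c)=0$. arXiv:2612.32129.

\end{thebibliography}

\end{document}
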